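# Coarea, degree and volume on metric manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study topological $n$-manifolds with a metric of locally finite Hausdorff $n$-measure and no other geometric hypothesis. Every such space carries a canonical integer-valued function $\theta$ that computes the local degrees of all Lipschitz maps. On $\{\theta>0\}$ the Sobolev coarea formula holds for every exponent. A closed oriented manifold has a nonzero $n$-cycle of finite mass exactly when $\theta$ is integrable, and for every $n\ge3$ we construct a sphere where it is not. This solves the existence problem for metric fundamental classes in the negative. We also determine the exact volume needed to approximate a length manifold by Riemannian metrics, prove Lipschitz-volume rigidity for all closed metric manifolds, and prove the sharp coarea inequality on surfaces conjectured by Esmayli, Ikonen and Rajala.

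## 1. Introduction

A *metric $n$-manifold*, $n\ge2$, is a separable metric space $X$, locally homeomorphic to $\mathbb R^n$, on whose compact sets $\mathcal H^n$ is finite. It is *closed* if it is compact and connected.

For $n=2$ these assumptions alone support a strong theory, built on the uniformization theorems of [NR1, NR2, MW]. No comparable uniformization is available for $n\ge3$. We determine which of four main parts of the theory survive.

### Previous results

**Coarea.** Esmayli, Ikonen and Rajala [EIR] proved a coarea inequality for monotone functions on metric surfaces with an upper gradient in $L^p$. Their constant is the sharp $4/\pi$ for $p\ge2$ and $800/\pi$ for $1\le p<2$, and they conjectured that $4/\pi$ always suffices. Meier and Ntalampekos [MN] treated continuous functions for $p\ge 2$. Using uniformization, Meier and Rajala [MR] split a metric surface into a rectifiable part and a part in which curves have zero length. Lytchak and Soultanis [LS] identified the minimal $2$-weak upper gradients on the first part.

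**Fundamental classes.** Let $X$ be closed and homeomorphic to an oriented Riemannian manifold $M$. A *metric fundamental class* is an integral $n$-cycle $T$ in the sense of [AK2] such that $\|T\|\le C\mathcal H^n$ and $\varphi_\#T=\deg(\varphi)[\![M]\!]$ for all Lipschitz $\varphi:X\to M$. Basso, Marti and Wenger [BMW] proved that it exists if $n=2$ or if $X$ is linearly locally contractible. Marti [M2] weakened the latter condition to an almost-everywhere version. Existence in general is recorded as open in [MS].

**Approximation.** Ntalampekos and Romney [NR1, NR2] approximated every metric surface by polyhedral surfaces of controlled area. Assuming finite Nagata dimension, Marti and Soultanis [MS] proved that three properties are equivalent: existence of a metric fundamental class, a uniform bound on local degrees, and approximation by bi-Lipschitz manifolds of locally controlled volume.

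**Rigidity.** A volume-preserving $1$-Lipschitz map of a closed $X$ onto a Riemannian manifold is known to be an isometry if $n=2$ [MN]. For orientable smoothable manifolds with $n\ge3$, this is known if $X$ is linearly locally contractible [BMW], or if the map has nonzero degree and porous subsets of $X$ are null [M1].

### New results

If $x$ is isolated in its fibre under a continuous map $f:X\to\mathbb R^n$, let $\iota(f,x)$ be the local degree of $f$ at $x$. Its absolute value does not depend on an orientation.

For a linear functional $\xi$ on an $n$-dimensional normed space, let $|\xi|$ be its dual norm, and define the coarea factor $\mathbf C(\xi)$ by
$$\int\mathcal H^{n-1}(B\cap\{\xi=t\})\,dt=\mathbf C(\xi)\,\mathcal H^n(B).$$
Among parallel sections of the unit ball the central one is largest, so
$$\mathbf C(\xi)\le\kappa_n|\xi|,\qquad \kappa_n=2\omega_{n-1}/\omega_n,\qquad \kappa_2=4/\pi .$$
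Here $\omega_n$ is the volume of the Euclidean unit ball. Equality is attained when the unit ball is a cylinder.

**Theorem A (multiplicity and coarea).** *On every metric $n$-manifold $X$ there is a Borel function $\theta:X\to\{0,1,2,\dots\}$, unique up to null sets, such that $R=\{\theta>0\}$ is countably $n$-rectifiable and the following hold.*

1. *For every Lipschitz $f:X\to\mathbb R^n$ and almost every $z$, the fibre $f^{-1}(z)$ is discrete and $|\iota(f,x)|=\theta(x)$ at each of its points.*
2. *In every nonempty open set, $\theta$ is odd on a set of positive measure.*
3. *Let $1\le p<\infty$, and let $u:X\to\mathbb R$ be measurable with minimal $p$-weak upper gradient $\rho_u\in L^p_{\rm loc}$. Then $R$ has a subset $R_u$ of full measure that is a countable union of compact sets on which $u$ is Lipschitz. The tangential differential satisfies $|du|=\rho_u$ almost everywhere on $R$, and for all Borel $w\ge0$,*
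$$\int_{\mathbb R}\int_{u^{-1}(t)\cap R_u}w\,d\mathcal H^{n-1}dt=\int_Rw\,\mathbf C(du)\,d\mathcal H^n\le\kappa_n\int_Rw\rho_u\,d\mathcal H^n .$$

We call $\theta$ the *multiplicity* of $X$. By (1), it is local and invariant under bi-Lipschitz homeomorphisms.

**Theorem B (cycles).** *Let $X$ be closed and oriented.*

- *If $\theta\in L^1$, there is an integral $n$-cycle $T$ with $C_n^{-1}\theta\mathcal H^n\le\|T\|\le C_n\theta\mathcal H^n$ such that $\varphi_\#T=\deg(\varphi)[\![M]\!]$ for every Lipschitz map $\varphi$ to a closed oriented Riemannian $n$-manifold $M$. Every $n$-cycle of finite mass in $X$ is a real multiple of $T$.*
- *If $\theta\notin L^1$, every $n$-cycle of finite mass in $X$ is zero.*

*In particular, a metric fundamental class exists if and only if $\theta\in L^\infty$.*

**Theorem C (a sphere without a fundamental class).** *For every $n\ge3$ there is a countably $n$-rectifiable set $X\subset\mathbb R^{n+2}$, homeomorphic to $\mathbb S^n$, with $\mathcal H^n(X)<\infty$ and $\theta\notin L^1$. Hence $X$ carries no nonzero $n$-cycle of finite mass. With its induced length metric, $X$ is a geodesic $n$-sphere of finite volume for which again $\theta\notin L^1$.*

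On an $n$-dimensional normed space, let $\mu$ be the Haar measure that gives the John ellipsoid of the unit ball volume $\omega_n$. The tangent norms then define a measure $\mu$ on $R$. On $R$ we have $\mathcal H^n\le\mu\le n^{n/2}\mathcal H^n$, and $\mu=\mathcal H^n$ where the tangent norms are Euclidean.

**Theorem D (Riemannian approximation).** *Let $M$ be a closed oriented smooth $n$-manifold, $n\ge3$. Let $d$ be a length metric inducing its topology, with $\mathcal H^n_d(M)<\infty$.*

1. *If $g_k$ are Riemannian metrics and $d_{g_k}\to d$ uniformly, then $\liminf\operatorname{vol}_{g_k}(V)\ge\int_V\theta\,d\mu$ for every open set $V$.*
2. *If $\theta\in L^1$, there are such metrics with $\operatorname{vol}_{g_k}\to\theta\mu$ weakly.*

*If the length assumption is dropped and $\theta\in L^1$, there are still metrics $d_k$, bi-Lipschitz equivalent to Riemannian ones and converging uniformly to $d$, with $\limsup\mathcal H^n_{d_k}(K)\le\int_K\theta\,d\mu$ for all compact $K$.*

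Thus the Ntalampekos–Romney approximation, in its Riemannian form, fails in every dimension $n\ge3$, and the least limiting volume is exactly $\int\theta\,d\mu$. Theorems A, B and D also remove the Nagata dimension hypothesis from [MS].

**Theorem E (rigidity).** *Let $X$ be a closed metric $n$-manifold and $M$ a closed Riemannian $n$-manifold with $\mathcal H^n(X)\le\operatorname{vol}(M)$. Every $1$-Lipschitz surjection $X\to M$ is an isometry.*

For a closed set $F$, let $F^\circ$ denote the union of the nondegenerate continua contained in $F$. A continuous function is *monotone* if it satisfies the maximum and minimum principles on relatively compact open sets.

**Theorem F (surfaces).** *Let $n=2$ and $1\le p<\infty$, and let $u$ be continuous with $\rho_u\in L^p_{\rm loc}$. Then $\rho_u=|du|\chi_R$ almost everywhere, and for all Borel $w\ge0$,*
$$\int_{\mathbb R}\int_{u^{-1}(t)^\circ}w\,d\mathcal H^1dt=\int_Rw\,\mathbf C(du)\,d\mathcal H^2\le\frac4\pi\int_Xw\rho_u\,d\mathcal H^2 .$$
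*If $u$ is monotone, then $u^{-1}(t)^\circ=u^{-1}(t)$, so the conjecture of [EIR] holds.*

For $n\ge3$ the restriction to $R$ in Theorem A(3) cannot be dropped, even for monotone Lipschitz functions. The surface $Y\subset\mathbb R^3$ of [EIR, §5] contains a Cantor set $C\subset\mathbb R^2\times\{0\}$ of positive area that no nonconstant rectifiable curve meets. On $Y\times\mathbb R^{n-2}$ the function $u(y,z)=y_1+\varepsilon z_1$ is monotone. On $C\times\mathbb R^{n-2}$ it has $\rho_u\le\varepsilon$, but coarea factor at least $1$.

### Method and sources

We change a Lipschitz map one component at a time. The other $n-1$ components have fibres of finite length. At a typical point, such a fibre meets suitable small spheres in at most two points, so the local degree depends on the remaining component only through two signs. This replaces local contractibility, porosity assumptions and Bate's perturbation theorem, which are used in [BMW, M1].

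Weighting area by local degree is classical in the theory of Lebesgue area, as is the special role of branching when $n\ge3$; see [Fe1]. The proof of Theorem D uses Ivanov's argument with John ellipsoids [Iv], the Hurewicz theorem in the manner of White [Wh], and thin tubes in the manner of Ferry and Okun [FO].

## 2. Standard facts

We write $|E|$ for Lebesgue measure and $S(x,r)=\{y:d(x,y)=r\}$. Rectifiable arcs are parametrized by arclength.

**(F1) Eilenberg's inequality** [EH]. If $g:X\to\mathbb R^k$ is Lipschitz, $k\le n$, and $w\ge0$ is Borel, then
$$\int^*\int_{g^{-1}(z)}w\,d\mathcal H^{n-k}\,dz\le C_n\operatorname{Lip}(g)^k\int w\,d\mathcal H^n.$$
For a Lipschitz map $g$ into a metric space and a Borel set $B$, we also have $\int\#(B\cap g^{-1}(z))\,d\mathcal H^k(z)\le\operatorname{Lip}(g)^k\mathcal H^k(B)$ [Fe2, 2.10.11].

**(F2) Density** [Fe2, 2.10.19]. If $\mathcal H^k$ is locally finite on a Borel set $A$, then $\limsup_{r\to0}\mathcal H^k(A\cap B(x,r))/(\omega_kr^k)\le1$ at $\mathcal H^k$-almost every $x\in A$.

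**(F3) Curves** [AT, Ch. 4]. A continuum of finite length is a Peano continuum, and countably many of its rectifiable arcs cover it up to an $\mathcal H^1$-null set. Let $\psi_i=d(x_i,\cdot)$, where $(x_i)$ is dense in $X$. A curve $\gamma$ parametrized by arclength has metric speed $1=\sup_i|(\psi_i\circ\gamma)'|$ almost everywhere.

**(F4) Rectifiable sets** [Ki, AK1]. A Lipschitz map $h$ from a compact set $E\subset\mathbb R^n$ to a metric space has at almost every $y$ a metric differential, which is a seminorm $\|\cdot\|_y$. The area formula holds with Jacobian $\omega_n/|\{\|\cdot\|_y\le1\}|$. Given $\varepsilon>0$, the set where $\|\cdot\|_y$ is a norm splits, up to a null set, into countably many compact pieces. On each piece $\|\cdot\|_y$ is within a factor $1+\varepsilon$ of a fixed norm, for which $h$ is $(1+\varepsilon)$-bi-Lipschitz. Lipschitz functions on rectifiable sets satisfy the coarea formula with factor $\mathbf C(du)$ [AK1, Theorem 9.4].

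A *chart* is a bi-Lipschitz map $h:E\to X$ with $E\subset\mathbb R^n$ compact. By exhaustion, (F4) and John's theorem,
$$X=X_0\sqcup\bigsqcup_iK_i,\qquad K_i=h_i(E_i),\tag{2.1}$$
where the $h_i$ are $C_n$-bi-Lipschitz charts and $X_0$ meets the image of every chart in a null set. We take each $K_i$ inside an oriented open set, and use the orientation of $X$ when one is given.

**(F5) Degree** [Do, Ch. VIII]. We use additivity and homotopy invariance of $\deg(f,U,z)$, over $\mathbb Z$ and, without orientations, modulo $2$. Let $g:X\to\mathbb R^{n-1}$ and $\varphi,\psi:X\to\mathbb R$ be continuous, let $U$ be open and relatively compact, and put $F=g^{-1}(z)$. Linear homotopy gives
$$\varphi\psi>0\text{ on }F\cap\partial U\ \Longrightarrow\ \deg((g,\varphi),U,(z,0))=\deg((g,\psi),U,(z,0)).\tag{2.2}$$
If $F\cap\partial U=\emptyset$, the choice $\psi=1$ shows that the degree vanishes.

Finally, let $U$ run through a countable base of small open sets. The sets $\{x\in U:\overline U\cap f^{-1}(f(x))=\{x\}\}$ are Borel and cover the domain of $\iota(f,\cdot)$. On each of them $f$ is injective and $\iota(f,\cdot)$ is locally constant. In particular, $\iota(f,\cdot)$ is Borel.

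## 3. Proof of Theorem A

Call a point $x$ of a closed set $F$ *thin* if, for every $r>0$, the radii $s<r$ with $\#(F\cap S(x,s))\le2$ form a set of positive measure.

**Lemma 3.1.** *Let $F\subset X$ be closed.*

- *(a) Each $x\in F\setminus F^\circ$ has arbitrarily small open neighbourhoods $U$ with $F\cap\partial U=\emptyset$.*
- *(b) If $F^\circ$ has locally finite length, then countably many rectifiable arcs in $F$ cover $\mathcal H^1$-almost all of $F^\circ$.*
- *(c) If $F$ has locally finite length, then $\mathcal H^1$-almost every point of $F$ is thin.*

*Proof.* (a) Let $N$ be a compact neighbourhood of $x$. Since $\{x\}$ is a component of $F\cap N$, it has arbitrarily small relatively clopen neighbourhoods there. Take one in the interior of $N$ and enlarge it slightly to an open set.

(b) For compact $N$, the set $F\cap N$ has only countably many nondegenerate components, since each has positive length. Apply (F3).

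(c) By (F1) and (F2), for almost every $x$ and all small $r$,
$$\int_0^r\#(F\cap S(x,s))\,ds\le\mathcal H^1(F\cap B(x,r))<3r.\qquad\square$$

Part (a) and (2.2) give
$$\iota(f,x)\ne0\ \Longrightarrow\ x\in f^{-1}(\ell)^\circ\ \text{ for every line }\ell\ni f(x).\tag{3.1}$$

**Lemma 3.2 (lifting lines).** *Let $f:X\to\mathbb R^n$ be Lipschitz and injective on a compact set $K$. Put $E=f(K)$ and $h=(f|_K)^{-1}$. Fix a unit vector $e$ and a locally integrable Borel function $\rho\ge0$.*

*For almost every line $\ell$ parallel to $e$ and almost every $y\in E\cap\ell$, the following holds with $F=f^{-1}(\ell)$ and $x=h(y)$. If $x\in F^\circ$, then $x$ is thin in $F$, and there is an arc $\gamma:[-a,a]\to F$ with $\gamma(0)=x$ such that:*

- *(i) $f(\gamma(s))=y+\tau(s)e$, where $\tau'(0)>0$ and $|\tau(s)|\ge\tau'(0)|s|/2$;*
- *(ii) both $I=\gamma^{-1}(K)$ and $\tau(I)$ have density $1$ at $0$, and $\gamma(s)=h(y+\tau(s)e)$ for $s\in I$;*
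- *(iii) as $s\to0$, $\ d(\gamma(s),x)/|s|\to1$ and $s^{-1}\int_0^s\rho\circ\gamma\to\rho(x)<\infty$.*

*Proof.* By (F1), for almost every $\ell$ the set $F$ has locally finite length and $\rho$ is locally integrable on it. Cover $F^\circ$ by arcs as in Lemma 3.1(b).

Discard the points that are not thin, the uncovered points of $F^\circ$, and the endpoints of the arcs. On each arc, discard the parameters at which $f\circ\gamma$ is not differentiable or (iii) fails, and the points of $\gamma^{-1}(K)$ that are not density points. These sets are $\mathcal H^1$-null, so their images in $\ell$ are null. The parameters where $(f\circ\gamma)'=0$ also have null image in $\ell$.

For any remaining $y$ with $x\in F^\circ$, shift, shorten and possibly reverse an arc through $x$. Only the density of $\tau(I)$ is left to check. With $c=\tau'(0)$, the set $\tau([-r,r])$ contains $[-cr+o(r),cr-o(r)]$. Since $\tau$ is Lipschitz, $|\tau([-r,r]\setminus I)|=o(r)$. $\square$

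Next is a metric-valued form of Stepanov's theorem on approximate partial derivatives.

**Lemma 3.3.** *Let $v$ be a continuous map from a compact set $E\subset\mathbb R^n$ to a metric space. Suppose that for each $i$, at almost every point $y\in E$ of almost every line parallel to $e_i$,*
$$\operatorname*{ap\,lim\,sup}_{t\to0}\ d(v(y+te_i),v(y))/|t|<\infty .$$
*Then, up to a null set, $E$ is a countable union of compact sets on which $v$ is Lipschitz.*

*Proof.* Choose $\eta>0$ with $2(1-(1-\eta)^n)<2^{-n}$. Put $D_n=E$. Given $D_i$, let $D_{i-1}$ consist of those $y\in D_i$ for which
$$\big|\{t\in[-r,r]:y+te_i\in D_i,\ d(v(y+te_i),v(y))\le L_ir\}\big|\ge2r(1-\eta)\quad\text{whenever }0<r<1/L_i.$$
This set is compact, and it increases to almost all of $D_i$ as $L_i\to\infty$. So $|E\setminus D_0|$ can be made arbitrarily small.

Let $L=\max L_i$, $y\in D_0$ and $r<1/L$. Move successively in the directions $e_1,\dots,e_n$. By Fubini's theorem, the set
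$$G(y)=\{z\in E:|z-y|_\infty\le r,\ d(v(z),v(y))\le nLr\}$$
has measure at least $(1-\eta)^n(2r)^n$. If $y,y'\in D_0$ and $|y-y'|_\infty=r$, their cubes overlap in measure at least $r^n$. Hence $G(y)\cap G(y')\neq\emptyset$, and $d(v(y),v(y'))\le2nLr$. Being bounded, $v$ is Lipschitz on $D_0$. $\square$

**Proposition 3.4.** *If $f:X\to\mathbb R^n$ is Lipschitz, then $f(\{x\in X_0:\iota(f,x)\ne0\})$ is null.*

*Proof.* Otherwise, by (F5) and inner regularity, this subset of $X_0$ contains a compact set $K$ on which $f$ is injective, with $|f(K)|>0$. By (3.1) and Lemma 3.2, the map $h=(f|_K)^{-1}$ satisfies the hypothesis of Lemma 3.3. Thus it is Lipschitz on a compact set of positive measure. There it is a chart whose image lies in $X_0$ and has positive measure, a contradiction. $\square$

Fix a chart $h:E\to X$ with image in an oriented open set. For Lipschitz $f:X\to\mathbb R^n$ put
$$E_f=\{y\in E:\det D(f\circ h)(y)\ne0\},\qquad m_f(y)=\iota(f,h(y))\operatorname{sgn}\det D(f\circ h)(y).$$
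Almost every fibre of $f$ is discrete by (F1). So, by the area formula, $m_f$ is defined almost everywhere on $E_f$.

**Proposition 3.5.** *For any two Lipschitz maps $f,f':X\to\mathbb R^n$, we have $m_f=m_{f'}$ almost everywhere on $E_f\cap E_{f'}$.*

*Proof.* At a point of $E_f\cap E_{f'}$, the basis exchange lemma lets us replace the components of $f$ one at a time by components of $f'$, keeping the determinant nonzero. There are finitely many possible sequences of replacements, and permuting components does not change $m_f$. We may therefore assume that $f=(g,\varphi)$ and $f'=(g,\psi)$.

Split $E_f\cap E_{f'}$, up to a null set, into compact pieces on which $f\circ h$ is bi-Lipschitz, and reparametrize each piece so that $f\circ h=\mathrm{id}$. We must show that for almost every $y$, with $x=h(y)$,
$$\iota(f',x)=\operatorname{sgn}(b)\,\iota(f,x),\qquad\text{where } b=\partial_n(\psi\circ h)(y)\ne0.\tag{3.2}$$
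This is a measurable condition, so it suffices to check it almost everywhere on almost every line parallel to $e_n$.

Let $F=g^{-1}(g(x))$. If $x\notin F^\circ$, both local degrees vanish by (3.1). Otherwise take $\gamma$ from Lemma 3.2. Then
$$\varphi(\gamma(s))-\varphi(x)=\tau(s),\qquad\psi(\gamma(s))-\psi(x)=b\,\tau(s)+o(s).$$
The second identity holds first for $s\in I$. It extends to all $s$ because $I$ has density $1$ at $0$ and both $\psi\circ\gamma$ and $\tau$ are Lipschitz.

Choose a small ball $U$ about $x$ with $\#(F\cap\partial U)\le2$. Both halves of $\gamma$ meet $\partial U$, so $F\cap\partial U=\{\gamma(s_-),\gamma(s_+)\}$ for some small $s_-<0<s_+$. At these two points, $\varphi-\varphi(x)$ and $b(\psi-\psi(x))$ have the same nonzero sign. Now (2.2) gives (3.2). $\square$

**Proof of A(1).** For each chart in (2.1), let $f_i:X\to\mathbb R^n$ be a Lipschitz extension of $h_i^{-1}$, and put $m_i=\iota(f_i,h_i(\cdot))$. Define $\theta=|m_i|\circ h_i^{-1}$ on $K_i$ and $\theta=0$ on $X_0$.

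Let $f$ be Lipschitz. Propositions 3.4 and 3.5 and the area formula show that for almost every $z$, each $x\in f^{-1}(z)$ satisfies one of two alternatives. Either $x\in X_0$ and $\iota(f,x)=0$, or
$$x=h_i(y),\qquad\det D(f\circ h_i)(y)\neq0,\qquad\iota(f,x)=m_i(y)\operatorname{sgn}\det D(f\circ h_i)(y).\tag{3.3}$$
This proves (1). Conversely, (1) determines $\theta$ almost everywhere on each $K_i$, and rectifiability of $R$ forces $\theta=0$ almost everywhere on $X_0$.

**Proof of A(2).** Inside the given open set choose a coordinate ball $U$, with a homeomorphism $\phi$ of $\overline U$ onto the closed unit ball. Take a Lipschitz map $f$ with $|f-\phi|<1/2$ on $\overline U$. Then $\deg(f,U,z)=\pm1$ for $|z|<1/2$. By (1), almost every such $z$ has a preimage in $U$ at which $\theta$ is odd. As $f$ is Lipschitz, these preimages cannot form a null set.

**Proof of A(3).** Let $\rho\in L^1_{\rm loc}$ be an upper gradient of $u$. By Lusin's theorem it suffices to work in a chart $h:E\to R$ such that $u\circ h$ is continuous and a Lipschitz extension $f$ of $h^{-1}$ has nonzero local degree on $h(E)$.

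Fix $e$. By (3.1), Lemma 3.2 provides arcs, and along them
$$|u(\gamma(s))-u(x)|\le(\rho(x)+o(1))\,d(\gamma(s),x).$$
So at almost every point of $E$ on almost every line parallel to $e$,
$$\operatorname*{ap\,lim\,sup}_{t\to0}\frac{|u(h(y+te))-u(h(y))|}{d(h(y+te),h(y))}\le\rho(h(y)).$$
Lemma 3.3 now gives $R_u$. The same estimate gives $|D(u\circ h)(y)e|\le\rho(h(y))\|e\|_y$ almost everywhere. Using a countable dense set of directions, we get $|du|\le\rho$ almost everywhere on $R$. There is $\rho_0\in L^p$ such that $\rho_u+\varepsilon\rho_0$ is an upper gradient for all $\varepsilon>0$. Hence $|du|\le\rho_u$.

Conversely, by (F4), almost all of $R$ is covered by disjoint compact sets $K$ on which $\operatorname{Lip}(u|_K)\le|du|+\varepsilon$. For $p$-almost every curve $\gamma$, parametrized by arclength, $u\circ\gamma$ is absolutely continuous with $|(u\circ\gamma)'|\le\rho_u\circ\gamma$. Moreover $|(u\circ\gamma)'|\le\operatorname{Lip}(u|_K)$ almost everywhere on $\gamma^{-1}(K)$. Minimality gives $\rho_u\le|du|+\varepsilon$ almost everywhere on $R$.

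The coarea formula follows by applying (F4) to the Lipschitz pieces of $R_u$. $\square$

## 4. Proof of Theorem B

If $\theta\in L^1$, put $T=\sum_ih_{i\#}[\![m_i]\!]$. This is an integer rectifiable current with the stated mass bounds. By (3.3) and the area formula,
$$T(w,\pi)=\int_{\mathbb R^n}\sum_{x\in\pi^{-1}(z)}w(x)\,\iota(\pi,x)\,dz$$
for Lipschitz $w:X\to\mathbb R$ and $\pi:X\to\mathbb R^n$. A map from a closed manifold to $\mathbb R^n$ has degree zero, so $T(1,\pi)=0$. This means that $\partial T=0$. The same formula in local coordinates on $M$ gives $\varphi_\#T=\deg(\varphi)[\![M]\!]$.

Now make no assumption on $\theta$, and let $T'$ be any $n$-cycle of finite mass. For Lipschitz $\Phi:X\to\mathbb S^n$, the constancy theorem gives $\Phi_\#T'=a(\Phi)[\![\mathbb S^n]\!]$. By the homotopy formula and Lipschitz approximation, $a(\Phi)$ depends only on the homotopy class of $\Phi$. By Hopf's theorem, $\Phi$ is homotopic to a fixed Lipschitz map of degree one followed by a Lipschitz self-map of $\mathbb S^n$. Thus $a(\Phi)=c\deg\Phi$ for a constant $c$.

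We localize this identity. Let $U$ be open with $\mathcal H^n(\partial U)=0$, let $\pi:X\to\mathbb R^n$ be Lipschitz, and let $D$ be an open ball with $\overline D\cap\pi(\partial U)=\emptyset$. Take a Lipschitz map $q:\mathbb R^n\to\mathbb S^n$ that equals a point $o$ off $D$ and maps $D$ diffeomorphically onto $\mathbb S^n\setminus\{o\}$, preserving orientation. The map equal to $q\circ\pi$ on $U$ and to $o$ elsewhere is Lipschitz. Its degree is $\deg(\pi,U,z)$ for $z\in D$. Hence $\pi_\#(T'\llcorner U)$ has density $c\deg(\pi,U,\cdot)$ off $\pi(\partial U)$.

The set $\pi(\partial U)$ is null, and it contributes nothing because $T'$ is normal [AK2, Theorem 3.9]. So for bounded Borel $w$,
$$T'(\chi_U\cdot w\circ\pi,\pi)=\int c\,w(z)\deg(\pi,U,z)\,dz.\tag{4.1}$$
In particular,
$$\int|c\deg(\pi,U,z)|\,dz\le\operatorname{Lip}(\pi)^n\|T'\|(U).\tag{4.2}$$

Using balls with null boundaries, partition $X$ up to a closed null set into finitely many small open cells, and let the mesh tend to zero along a sequence. Take $\pi=f_i$ with $\operatorname{Lip}(f_i)\le C_n$, and sum (4.2) over the cells that meet $K_i$. For almost every $z\in E_i$, the point $h_i(z)$ is eventually the only point of its fibre in the closure of its cell. Fatou's lemma gives
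$$\int_{K_i}|c|\,\theta\,d\mathcal H^n\le C_n\|T'\|(K_i).$$
Summing over $i$, we find that $c=0$ or $\theta\in L^1$.

If $\theta\in L^1$, replace $T'$ by $T'-cT$. In both cases we may then assume $c=0$. By (4.1), $T'(\chi_U,\pi)=0$ for all cells $U$ and all $\pi$. Since $\|T'\|$ vanishes on $\mathcal H^n$-null sets [AK2, Theorem 3.9], approximation by step functions gives $T'=0$. $\square$

## 5. Proof of Theorem C

**Spheres of bounded volume and large multiplicity.** Fix $k\ge3$. Write points of $\mathbb S^n\subset\mathbb C\times\mathbb R^{n-1}$ as $(\zeta,\eta)$, and put $\Sigma_0=\{\zeta=0\}\cong\mathbb S^{n-2}$. Let $\sigma$ and $\sigma_0$ be the normalized volume measures of $\mathbb S^n$ and $\Sigma_0$.

The measure $(1-1/k)\sigma_0+\sigma/k$ has full support, and it has no atoms because $n\ge3$. By the Oxtoby–Ulam theorem [OU], applied to a cube with its boundary collapsed, some homeomorphism $H$ of $\mathbb S^n$ carries it to $\sigma$. Thus $\Sigma=H(\Sigma_0)$ satisfies
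$$\sigma(\mathbb S^n\setminus\Sigma)=1/k.$$

On $\mathbb S^n\setminus\Sigma$ put $a_0=(\zeta/|\zeta|)\circ H^{-1}$. Approximate $a_0$ by a smooth circle-valued map $a=a_0e^{ib}$, with $b$ real and continuous. A partition of unity with small coefficients gives a smooth function $\delta>0$ on $\mathbb S^n\setminus\Sigma$ with
$$\delta\le\min\{1,\operatorname{dist}(\cdot,\Sigma)\},\qquad|\nabla\delta|+\delta|\nabla a|\le1.$$
Define a subset of $\mathbb S^n\times\mathbb C$ by
$$Y_k=(\Sigma\times\{0\})\cup\{(y,w):y\notin\Sigma,\ w^k=\delta(y)^ka(y)\}.$$
Consider the map
$$(re^{i\alpha},\eta)\longmapsto\big(y,\ \delta(y)e^{i\alpha+ib(y)/k}\big),\qquad y=H(re^{ik\alpha},\eta),$$
whose second coordinate is taken to be $0$ when $r=0$. It is a continuous bijection $\mathbb S^n\to Y_k$, hence a homeomorphism.

Over $\mathbb S^n\setminus\Sigma$, the set $Y_k$ consists locally of $k$ smooth graphs of slope at most $1$. Therefore
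$$\mathcal H^n(Y_k)\le(1+2^{n/2})\operatorname{vol}(\mathbb S^n).\tag{5.1}$$
The projection $Y_k\to\mathbb S^n$ is Lipschitz and has degree $\pm k$. It is isometric on $\Sigma\times\{0\}$, and each point of $\Sigma$ has exactly one preimage. By Theorem A(1),
$$\theta=k\quad\text{almost everywhere on }\Sigma\times\{0\}.\tag{5.2}$$

Spherical geodesics lift to $Y_k$ from any starting point, with length multiplied by at most $\sqrt2$. So the length metric of $Y_k$ induces its topology and has diameter bounded independently of $k$. It is also uniformly bi-Lipschitz to the original metric on $\Sigma\times\{0\}$. Thus (5.2), and (5.1) with a larger constant, hold for the length metric too.

**Assembly.** Embed all the $Y_k$ in $B(0,4)\subset\mathbb R^{n+1}\times\mathbb R$ by the fixed smooth embedding
$$(y,w)\mapsto((2+\operatorname{Re}w)y,\operatorname{Im}w),\qquad |w|\le1.$$
The last coordinate has a positive maximum on $Y_k$. This is attained at a smooth point $q_k$ with horizontal tangent space.

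Choose a convergent sequence $p_j\in\mathbb S^n\times\{0\}$ and radii $r_j=c2^{-j}$ such that the balls $\overline B(p_j,10r_j)$ are disjoint. Choose integers $k_j\ge\max\{3,r_j^{-n}\}$. Let $Y^j$ be the translate of $r_jY_{k_j}$ in which $q_{k_j}$ lies at distance $r_j$ directly below $p_j$.

The vertical segment between these two points meets $Y^j$ and $\mathbb S^n\times\{0\}$ only at its ends, where it is normal to both. Form the connected sum along it. That is, remove a tiny smooth disc at each end, and insert a thin tube of volume at most $r_j^n$ and intrinsic diameter $O(r_j)$. Let $X$ be the result of doing this for all $j$.

By Brown's generalized Schoenflies theorem, $Y^j$ minus the open disc is a closed $n$-ball. So $X$ arises from $\mathbb S^n$ by replacing disjoint discs by topological balls with the same boundaries and with diameters tending to zero. Hence $X$ is homeomorphic to $\mathbb S^n$. The inserted balls have intrinsic diameter $O(r_j)$, so the length metric induces the same topology.

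The set $X$ is rectifiable by construction. For either metric, (5.1), (5.2) and the locality of $\theta$ give
$$\mathcal H^n(X)\le C+C\sum_jr_j^n<\infty,\qquad\int_X\theta\,d\mathcal H^n\ge C^{-1}\sum_jk_jr_j^n=\infty.$$
Theorem B completes the proof. $\square$

Codimension two is optimal. A topological $n$-sphere of finite volume in $\mathbb R^{n+1}$ bounds a set of finite perimeter, and so carries a nonzero integral cycle.

## 6. Proof of Theorem D

### The lower bound

We prove (1) for any compatible metric $d$ of finite volume, under the weaker assumption that some metrics $d_k\le d_{g_k}$ converge uniformly to $d$.

Let $h:E\to R$ be a chart that is $(1+\varepsilon)$-bi-Lipschitz for a norm $\|\cdot\|$ whose John ellipsoid is the Euclidean unit ball. By John's theorem there are finitely many Euclidean unit vectors $v_a$ and weights $c_a>0$ with
$$|\langle v_a,\cdot\rangle|\le\|\cdot\|,\qquad\sum c_av_a\otimes v_a=\mathrm{Id},\qquad\sum c_a=n.$$
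Extend $\langle v_a,h^{-1}\rangle$ to a $(1+\varepsilon)$-Lipschitz function $\varphi_a$ on $(M,d)$, and put
$$\varphi_a^k(x)=\inf_z\big(\varphi_a(z)+(1+\varepsilon)d_k(x,z)\big).$$
The maps $f^k=\sum c_a\varphi_a^kv_a$ converge uniformly to $f=\sum c_a\varphi_av_a$, which extends $h^{-1}$.

Since $|\sum c_at_av_a|^2\le\sum c_at_a^2$, the squared Hilbert–Schmidt norm of $df^k$ with respect to $g_k$ is at most $n(1+\varepsilon)^2$. So the Jacobian of $f^k$ is at most $(1+\varepsilon)^n$.

Let $W\supset h(E)$ be open. For almost every $y\in E$, we have $|\iota(f,h(y))|=\theta(h(y))$, and every point of every fibre $(f^k)^{-1}(y)$ has local degree $\pm1$. By stability of the degree, $\#(W\cap(f^k)^{-1}(y))\ge\theta(h(y))$ for large $k$. Fatou's lemma and the area formula give
$$\int_{h(E)}\theta\,d\mu\le(1+\varepsilon)^{2n}\liminf_k\operatorname{vol}_{g_k}(W).$$
By (F4), $R\cap V$ is exhausted in measure by finite disjoint unions of such chart images. These have disjoint neighbourhoods in $V$. Sum and let $\varepsilon\to0$.

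### The upper bound

Assume $\theta\in L^1$, and let $T$ be the cycle from Theorem B. Fix $\varepsilon>0$ and a Riemannian metric $g_0$ on $M$. Below, $\varepsilon'$ denotes varying quantities that depend only on $\varepsilon$ and $(M,d)$ and tend to $0$ with $\varepsilon$. Steps 1 and 2 do not use that $d$ is a length metric.

The distances to the points of a fine net define a map $f:M\to\ell_\infty^N$, $N>n$, with
$$d(x,y)-\varepsilon\le\|f(x)-f(y)\|\le d(x,y).$$
Let $\mathbf A$ denote the $\mu$-area, counted with multiplicity, of a rectifiable current in $\ell^N_\infty$ or of a Lipschitz map $(M,g_0)\to\ell_\infty^N$. Linear contractions do not increase $\mu$, so $\mathbf A(f_\#T)\le\int\theta\,d\mu$.

**Step 1: a polyhedral cycle.** Let $L$ be the union of the closed cubes of the grid $\varepsilon\mathbb Z^N$ that meet $f(M)$. It is a neighbourhood of $f(M)$.

By the strong approximation theorem [Fe2, 4.2.20], the image of $f_\#T$ under a suitable diffeomorphism is a polyhedral chain plus an integral current of arbitrarily small mass. The diffeomorphism is uniformly close to the identity and has Lipschitz constant close to $1$. The small remainder has polyhedral boundary, so the deformation theorem [Fe2, 4.2.9] replaces it by a homologous polyhedral chain of small mass.

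We obtain integral polyhedral cycles, homologous to $f_\#T$ in $L$, that converge weakly to $f_\#T$ with convergence of Euclidean mass. The integrand of $\mathbf A$ is continuous. By Reshetnyak's continuity theorem [AFP, Theorem 2.39], one of these cycles, $P$, satisfies
$$\mathbf A(P)\le\int\theta\,d\mu+\varepsilon .$$

Since $\mathcal H^{n+1}(f(M))=0$, successive radial projections from omitted points deform $f$, within the cubes of $L$, to a $d$-Lipschitz map $f_1$ into the $n$-skeleton of $L$. Subdivide the grid to a triangulation in which $P$ is simplicial. Take a smooth triangulation of $M$, with simplices of $d$-diameter at most $\varepsilon$, on which $f_1$ has a simplicial approximation $f_0$.

The cycles $f_{1\#}T$ and $f_{0\#}[M]$ are equal. Indeed, by Theorem B, the coefficient of an $n$-face in either cycle is the degree of the map to $\mathbb S^n$ obtained by collapsing the complement of that face. The homology of integral currents in $L$ is simplicial homology [Fe2, 4.4.1]. Hence
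$$P-f_{0\#}[M]=\partial Q$$
for an integral simplicial chain $Q$ in $L$.

**Step 2: realizing $P$ by a map.** We construct a piecewise linear map $G:M\to\ell^N_\infty$ with
$$\|G-f\|\le\varepsilon',\qquad\mathbf A(G)=\mathbf A(P).\tag{6.1}$$

Let $\tau$ range over the positively oriented $n$-simplices of $M$, and $\omega$ over its $(n-1)$-simplices, each with a fixed orientation. Call a chain *near* $\tau$ or $\omega$ if it lies within $\varepsilon'$ of the $f$-image of that simplex. Assign each simplex of $P$ and of $Q$ to one nearby $\tau$. This gives $P=\sum P_\tau$ and $Q=\sum Q_\tau$. The chains
$$e_\tau=P_\tau-f_{0\#}\tau-\partial Q_\tau$$
are near $\tau$ and sum to zero.

Fix an $n$-simplex $\sigma$ of the target. Its coefficients in the chains $e_\tau$ form a $0$-chain of total weight zero on the dual graph of $M$. The support of this $0$-chain has $d$-diameter at most $\varepsilon'$, because $f$ is almost isometric. By uniform local connectedness of $M$, it bounds a $1$-chain whose support has diameter at most $\varepsilon'$. Doing this for every $\sigma$ yields $n$-chains $b_\omega$ near $\omega$ with
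$$e_\tau=\sum_\omega[\tau:\omega]\,b_\omega,$$
where $[\tau:\omega]$ is the incidence number.

Let $\Delta$ be a box made of grid cubes. Its simplicial $(n-1)$-skeleton $\Delta^{(n-1)}$ is $(n-2)$-connected. Since $n\ge3$, the Hurewicz theorem identifies $\pi_{n-1}(\Delta^{(n-1)})$ with the group of simplicial $(n-1)$-cycles in $\Delta$.

Put $G=f_0$ on the $(n-2)$-skeleton of $M$. On each $\omega$, obtain $G$ from $f_0$ by inserting in the interior a sphere that represents $\partial b_\omega$. This can be done in the $(n-1)$-skeleton of a box near $\omega$. For a suitable box $\Delta_\tau$ near $\tau$, the map $G|_{\partial\tau}$ then represents
$$\partial f_{0\#}\tau+\partial e_\tau=\partial P_\tau\quad\text{in }\pi_{n-1}(\Delta_\tau^{(n-1)}).$$

Choose disjoint small $n$-simplices in the interior of $\tau$, one for each simplex of $P_\tau$ counted with multiplicity. Map them affinely onto those simplices, with the orientations prescribed by $P_\tau$. The classes of the inner boundary spheres add up to the class of $G|_{\partial\tau}$. So $G$ extends over the rest of $\tau$ with values in $\Delta_\tau^{(n-1)}$. By relative simplicial approximation, all these maps can be chosen piecewise linear. The parts mapped into the $(n-1)$-skeleton have zero area, and (6.1) follows.

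By mollification we may assume that $G$ is smooth, with $\mathbf A(G)\le\int\theta\,d\mu+2\varepsilon$.

**Step 3: short paths.** Now let $d$ be a length metric. Choose $\delta>0$ with $\delta\operatorname{Lip}_{g_0}(G)\le\varepsilon$, and a finite $\delta$-net $\{x_i\}$ for $g_0$.

For each pair $i\neq j$, let $c$ be the closed curve that follows a unit-speed $d$-geodesic from $x_i$ to $x_j$ and back. Approximate $c$, to within $\delta$ in $d_{g_0}$, by a smooth embedded circle $\alpha$. Since $n\ge3$, these circles can be taken pairwise disjoint. Let $\tilde c$ be a smooth $1$-Lipschitz closed curve within $\varepsilon$ of $f\circ c$.

Near $\alpha$, let $\varrho$ be the $g_0$-distance to $\alpha$ and $s$ the parameter of the nearest point. Let $\chi$ be a smooth decreasing function equal to $1$ near $0$ and to $0$ near $[1,\infty)$. For small $r$ put
$$G_r=(1-\chi(\varrho/r))\,G+\chi(\varrho/r)\,\tilde c(s)$$
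in each tube $\{\varrho<r\}$, and $G_r=G$ elsewhere. Then $\|G_r-f\|\le\varepsilon'$.

In the tubes, $dG_r$ is a bounded term plus a rank-one term of size $O(1/r)$. The tubes have volume $O(r^{n-1})$, so
$$\mathbf A(G_r)\le\mathbf A(G)+O(r^{n-2}).$$
Each radial segment of a tube has $G_r$-image of length at most $\varepsilon'$. The circles have codimension at least two, so the intrinsic $g_0$-distance in the complement of the tubes exceeds $d_{g_0}$ by at most $o(1)$ as $r\to0$. Fix a sufficiently small $r$.

Given $x,y\in M$, choose net points $x_i,x_j$ within $\delta$ of them. Join $x$ to $y$ as follows. Leave radially the tube containing $x$, if there is one. Travel outside the tubes to the tube of the pair $(i,j)$, enter it radially near $x_i$, and follow its core to the vicinity of $x_j$. Then proceed to $y$ in the same way. If $i=j$, omit the core. The core part has $G_r$-length at most $d(x_i,x_j)\le d(x,y)+\varepsilon'$. The other parts have total $G_r$-length at most $\varepsilon'$.

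**Step 4: the metric.** Consider the continuous field of norms
$$N_\eta(v)=\big(\|dG_r(v)\|^2+\eta^2|v|_{g_0}^2\big)^{1/2}.$$
Its John ellipsoids define a continuous Riemannian metric $g$ with $N_\eta\le|\cdot|_g\le\sqrt n\,N_\eta$. On the cores $dG_r$ has rank at most one, so there $N_\eta$ is Euclidean and equals $|\cdot|_g$.

As $\eta\to0$, we have $\operatorname{vol}_g(M)\to\mathbf A(G_r)$. Also $d_g(x,y)\ge\|G_r(x)-G_r(y)\|\ge d(x,y)-\varepsilon'$. The paths of Step 3 have $g_0$-length bounded independently of $x,y,\eta$, so they give $d_g\le d+\varepsilon'$ for small $\eta$.

Replace $g$ by a slightly larger smooth metric and let $\varepsilon\to0$. We obtain metrics $g_k$ with $d_{g_k}\to d$ uniformly and $\limsup\operatorname{vol}_{g_k}(M)\le\int\theta\,d\mu$. Together with (1), this gives weak convergence of the volumes.

If $d$ is not a length metric, omit Step 3 and define $g_k$ from $G$. Put
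$$d_k(x,y)=\max\{\|G(x)-G(y)\|,\ \eta\,d_{g_0}(x,y)\}.$$
These metrics are bi-Lipschitz equivalent to $d_{g_0}$, converge uniformly to $d$, and satisfy $d_k\le d_{g_k}$. The lower bound applies, so again $\operatorname{vol}_{g_k}\to\theta\mu$ weakly. Since $\mathcal H^n_{d_k}\le\operatorname{vol}_{g_k}$, the last assertion follows. $\square$

## 7. Proof of Theorem E

Let $f:X\to M$ be a $1$-Lipschitz surjection. By (F1), for Borel $B\subset X$,
$$\int_M\#(B\cap f^{-1}(z))\,dz\le\mathcal H^n(B).$$
Apply this to $B$ and to its complement. Surjectivity and the volume assumption force equality. So almost every fibre is a single point, and $\operatorname{vol}(f(B))=\mathcal H^n(B)$.

Apply Theorem A(1) in local coordinates on $M$. At almost every $x$, the parity of $\theta(x)$ equals the mod $2$ degree of $f$. By A(2), this degree is $1$. Hence $\theta$ is odd almost everywhere, and $X$ is rectifiable.

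In a chart $h$, the metric differential of $f\circ h$ is at most that of $h$, and their Jacobians agree almost everywhere. So the two norms agree. Fix $\varepsilon>0$. By (F4), $X$ is the union of a null set $N$ and disjoint Borel sets on each of which $d(x,x')\le(1+\varepsilon)d_M(f(x),f(x'))$. Let $X_1$ be the set of points that are alone in their fibre, and include $X\setminus X_1$ in $N$.

Take $(1+\varepsilon)$-bi-Lipschitz coordinates from an open set $D\subset M$ onto a Euclidean ball. By (F1), in each direction, the preimage of almost every coordinate line meets $N$ in zero length. For a segment $\sigma$ of such a line,
$$\mathcal H^1(f^{-1}(\sigma))\le(1+\varepsilon)\mathcal H^1(\sigma).\tag{7.1}$$

Some continuum in $f^{-1}(\sigma)$ joins the fibres over the endpoints $z_0,z_1$ of $\sigma$. Otherwise $f^{-1}(\sigma)$ splits into disjoint compact sets $C_0\supset f^{-1}(z_0)$ and $C_1\supset f^{-1}(z_1)$. Take an open set $U\supset C_0$ with $\overline U\cap C_1=\emptyset$. Then $\sigma$ misses $f(\partial U)$, so the mod $2$ degree of $f|_U$ is constant along $\sigma$. But it is $1$ at $z_0$ and $0$ at $z_1$.

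Let $x,x'\in X_1$ have images in $D$. Approximate the segment between $f(x)$ and $f(x')$ by segments satisfying (7.1). By compactness, the fibres over their endpoints converge to $x$ and $x'$. The diameter of a continuum is at most its length, so
$$d(x,x')\le(1+\varepsilon)^3d_M(f(x),f(x')).$$
As $M$ is geodesic and $f(X_1)$ is dense, chaining gives this for all $x,x'\in X_1$. The set $X_1$ has full measure, so it is dense by A(2). Letting $\varepsilon\to0$ shows that $f$ is an isometry. $\square$

## 8. Proof of Theorem F

Let $n=2$. We use two facts of plane topology.

**(P1)** If a compact planar set separates two points, then so does one of its components. If that component is a Peano continuum, it contains a separating Jordan curve [Wi, II.5.20 and IV.6.7].

**(P2)** If $F$ is closed and $x\in F\setminus F^\circ$, then arbitrarily small Jordan curves disjoint from $F$ surround $x$ [Why, p. 35].

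A curve $\beta$ *crosses* a level set of a continuous function $\varphi$ at $x=\beta(0)$ if $\varphi(\beta(s))-\varphi(x)$ has the sign of $s$ for all small $s\neq0$. In that case $\varphi-\varphi(x)$ takes both signs on every small Jordan curve around $x$. By (P2),
$$x\in\varphi^{-1}(\varphi(x))^\circ.\tag{8.1}$$

A decomposition of the following kind was obtained by uniformization in [MR]; see also [LS, §3]. We need it for our set $R$, and give a direct proof.

**Lemma 8.1.** *There is an $\mathcal H^2$-null set $N$ such that every rectifiable curve has zero length in $X\setminus(R\cup N)$.*

*Proof.* Fix one of the functions $\psi_i$ of (F3) and call it $\varphi$. Let $W$ be the set of points $\beta(0)$, where $\beta$ is a Lipschitz curve defined around $0$ with
$$\liminf_{s\to0}\frac{\varphi(\beta(s))-\varphi(\beta(0))}{s}>0.$$
By the Arzelà–Ascoli theorem, $W$ is $\sigma$-compact.

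*Step 1: for almost every $t$, the set $F=\varphi^{-1}(t)$ meets $W\setminus R$ in zero length.*

For almost every $t$, the set $F$ has locally finite length, and A(1) holds for each map $(\varphi,\psi_j)$ at almost every value $(t,t')$. By (8.1), Lemma 3.1 and (F3), $\mathcal H^1$-almost every $x\in F\cap W$ has these properties:

- $x$ is thin in $F$;
- $x$ is an interior point of an arc in $F$ along which some $\psi_j$ has nonzero derivative at $x$;
- $|\iota((\varphi,\psi_j),x)|=\theta(x)$.

For the last property, note that the derivative of $\psi_j$ along an arc vanishes almost everywhere on the preimage of a null set.

Choose a small sphere $S(x,s)$ of finite length that meets $F$ in at most two points. By (P1), it contains a Jordan curve $J$ around $x$. Each half of the arc meets $J$. So $J\cap F$ consists of two points, at which $\psi_j-\psi_j(x)$ has opposite signs. Since $x\in W$, the function $\varphi-t$ has opposite signs on the two remaining arcs of $J$. Thus $(\varphi-t,\psi_j-\psi_j(x))$ has winding number $\pm1$ along $J$, and $x\in R$.

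*Step 2: from level sets to curves.*

By (F2), almost all of $W\setminus R$ is covered by countably many compact subsets $B$, each satisfying $\mathcal H^2(B\cap B(y,r))\le4r^2$ for all $y\in B$ and $r<r_B$. Fix such a set $B$ and a large integer $k$.

By Step 1, for almost every $t\in\varphi(B)$, the set $B\cap\varphi^{-1}(t)$ has a finite cover $\mathcal B_k(t)$ by open balls centred in $B$ whose radii sum to less than $2^{-k}$. By compactness the same cover works for nearby levels. So we can make $\mathcal B_k$ a Borel function of $t$ with countably many values. Put
$$w_k(x)=\int_{\varphi(B)}\ \sum_{B(y,r)\in\mathcal B_k(t)}r^{-1}\chi_{B(y,2r)}(x)\,dt.$$
Then $\int_Bw_k\,d\mathcal H^2\le16\cdot2^{-k}|\varphi(B)|$. Hence $w=\sum_kw_k$ is finite almost everywhere on $B$.

Let $\beta$ be a $1$-Lipschitz curve on a compact interval, and let $I=\beta^{-1}(B\cap\{w\le m\})$. Then $\int_Iw_k\circ\beta\to0$. Suppose that $s_0\in I$ is a density point and that $t=\varphi(\beta(s_0))$ satisfies Step 1. Some ball of $\mathcal B_k(t)$ contains $\beta(s_0)$, so for large $k$,
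$$\int_I\ \sum_{B(y,r)\in\mathcal B_k(t)}r^{-1}\chi_{B(y,2r)}(\beta(s))\,ds\ge1.$$
Fubini's theorem and Fatou's lemma give $|\varphi(\beta(I))|=0$. So $(\varphi\circ\beta)'=0$ almost everywhere on $I$.

Thus there is a null set $N_\varphi$, independent of $\beta$, such that $(\varphi\circ\beta)'=0$ almost everywhere on $\beta^{-1}(W\setminus(R\cup N_\varphi))$. Let $N=\bigcup_iN_{\psi_i}$. If $\beta$ is parametrized by arclength, then at almost every $s$ some $(\psi_i\circ\beta)'(s)$ is nonzero, and $\beta(s)$ lies in the corresponding set $W$. Hence $\beta(s)\in R\cup N$ for almost every $s$. $\square$

The next lemma adapts the covering argument of [EIR, §3] to functions that need not be monotone.

**Lemma 8.2.** *If $u$ is continuous with an upper gradient $\rho\in L^1_{\rm loc}$, then for every relatively compact open set $V$,*
$$\int^*\mathcal H^1(u^{-1}(t)^\circ\cap V)\,dt\le C\int_V\rho\,d\mathcal H^2.$$

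*Proof.* Exhaust $X$ by compact sets $X_j$. Let $A_j$ be the union of the continua in $X_j$ of diameter at least $1/j$ on which $u$ is constant. The sets $A_j$ are compact and increase to $A=\bigcup_tu^{-1}(t)^\circ$. It suffices to bound the contribution of each $A_j$.

Put $\nu=\rho\mathcal H^2$. Let $x\in V$, let $r$ be small, and let $r<s<2r$. Any of the above continua that meets $B(x,r)$ contains a subcontinuum of $\overline B(x,2r)$ joining $B(x,r)$ to $S(x,2r)$. By (P1), it meets $S(x,s)^\circ$. If $S(x,s)$ has finite length, its nondegenerate components are countable in number and arcwise connected. Hence $|u(S(x,s)^\circ)|\le\int_{S(x,s)}\rho\,d\mathcal H^1$. Integrating in $s$ gives
$$r\,|u(A_j\cap B(x,r))|\le C\nu(B(x,2r)).$$
Therefore, if a set $E\subset V$ is covered by balls $B(x_i,r_i)$ with $x_i\in V$ and $r_i<\eta$, where $\eta$ is small, then
$$\int^*\mathcal H^1_{2\eta}(A_j\cap E\cap u^{-1}(t))\,dt\le C\sum_i\nu(B(x_i,2r_i)).\tag{8.2}$$

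Let $V_0$ be the set of $x\in V$ with $\nu(B(x,10r))\le1000\,\nu(B(x,r))$ for arbitrarily small $r$. The $5r$-covering theorem gives arbitrarily fine covers of $V_0$ for which the right side of (8.2) is at most $C\nu(V)$.

By iteration, every other point of $V$ lies in one of the sets
$$V_m=\{x\in V:\nu(B(x,r))\le mr^3\text{ for all }r<1/m\},\qquad m\ge1.$$
Cover $V_m$ by balls centred in it, with $r_i<\eta$ and $\sum r_i^2\le C(\mathcal H^2(V)+1)$. The right side of (8.2) is then $O(\eta)$. Let $\eta\to0$ and use monotone convergence. $\square$

We now prove Theorem F. Almost every curve has zero length in a given null set. So Lemma 8.1 gives $\rho_u=0$ almost everywhere off $R$, and A(3) gives $\rho_u=|du|\chi_R$.

By Lemma 8.2 and outer regularity, for almost every $t$ the set $u^{-1}(t)^\circ$ has locally finite length and meets the null set $N\cup(R\setminus R_u)$ in zero length. Lemmas 3.1(b) and 8.1 then give
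$$\mathcal H^1(u^{-1}(t)^\circ\setminus R_u)=0\quad\text{for almost every }t.$$

Conversely, work in a chart $h$ in $R$, at a point where Lemma 3.2 applies and $D(u\circ h)(y)e\ne0$ for a coordinate direction $e$. By (ii) and (iii), $u\circ\gamma$ has nonzero derivative at $0$. So $\gamma$ or its reverse crosses a level set of $u$. By (8.1) and Fubini's theorem, almost every point of $R$ with $du\ne0$ lies in the $\sigma$-compact set $A=\bigcup_tu^{-1}(t)^\circ$. Theorem A(3) with $w=\chi_{R\setminus A}$ now gives
$$\mathcal H^1\big((u^{-1}(t)\cap R_u)\setminus u^{-1}(t)^\circ\big)=0\quad\text{for almost every }t.$$
The formula of Theorem F follows from these two identities and A(3).

Finally, let $u$ be monotone and suppose that $x\in u^{-1}(t)\setminus u^{-1}(t)^\circ$. By (P2), $u-t$ has a constant nonzero sign on a small Jordan curve around $x$. This contradicts monotonicity. $\square$
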